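\documentclass[12pt]{amsart}
\usepackage{amssymb,enumerate}
\newcommand{\R}{\mathbb R}
\newcommand{\M}{\mathbb M}
\newcommand{\B}{\mathbb B}
\newcommand{\Sp}{\mathbb S}
\newcommand{\eps}{\varepsilon}
\newcommand{\dbm}{d_{\mathrm{BM}}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\cl}{cl}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title[Stability of the minimal Jung constant]{Stability of the minimal Jung constant in Minkowski and Banach spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section*{Abstract}
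The Blaschke-Santal\'o diagram for the inradius, diameter, and circumradius of a Minkowski space degenerates to a segment exactly if the unit ball is a parallelotope. We prove that this characterization is stable, with constants independent of the dimension. If $2R\le(1+\eps)D$ for all convex bodies and $\eps\le1/30$, then the unit ball has Banach-Mazur distance at most $1+2\eps+15\eps^2$ from the cube, and the factor $2$ is optimal. From dimension four on, an estimate of the same order follows from testing subdimensional sets only. We then extend the result to all real Banach spaces, with the cube replaced by the unit ball of a $1$-injective space. In particular, every $\lambda$-injective real Banach space with $\lambda$ close enough to $1$ is isomorphic to a $1$-injective one.

\section{Introduction}

Let $\M^n=(\R^n,\norm{\cdot})$ be a \emph{Minkowski space} with unit ball $\B$, and let $r(K)$, $D(K)$, and $R(K)$ denote the \emph{inradius}, \emph{diameter}, and \emph{circumradius} of a non-empty compact convex set $K$. The \emph{Jung constant} $j(\M^n)$ is the largest value of $R(K)/D(K)$. It lies between $1/2$ and $n/(n+1)$ \cite{Bohnenblust}. It also determines the height of the \emph{$(r,D,R)$-diagram}, the set of all points
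\[
\left(\frac{r(K)}{R(K)},\frac{D(K)}{2R(K)}\right),
\]
whose second coordinates range from $1/(2j(\M^n))$ to $1$.

Brandenberg, Gonz\'alez Merino, and Runge \cite{BGR} investigate the norms for which parts of the boundary of this diagram collapse. Parallelotopes appear twice in their study. First, the whole diagram is a segment, that is, $j(\M^n)=1/2$, if and only if $\B$ is a parallelotope \cite{ngons,SzNagy}. Second, let $j_{n-1}$ be the largest value of $R(K)/D(K)$ among subdimensional sets, which determines the length of the boundary part $r=0$. For $n\ge4$, already $j_{n-1}=1/2$ forces a parallelotope \cite[Theorem 1.1]{BGR}.

It is natural to ask whether a \emph{thin} diagram forces the unit ball to be \emph{close} to a parallelotope. For fixed $n$ this follows from compactness, so the real question is whether the dimension matters. Our first result shows that it does not. We write $\dbm$ for the Banach-Mazur distance.

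\begin{theorem}\label{thm:finite}
Let $\M^n$ be a Minkowski space with $2j(\M^n)=1+\eps$ and $\eps\le\frac1{30}$. Then
\[
1+\eps\le\dbm(\M^n,\ell_\infty^n)\le1+2\eps+15\eps^2 .
\]
The coefficient $2$ cannot be replaced by a smaller one.
\end{theorem}

The second characterization is stable in the same sense. The factor in the next theorem blows up at $n=3$, as it must, because the $3$-dimensional cross-polytope has $j_2=1/2$ and $j=3/4$ \cite{BGR}.

\begin{theorem}\label{thm:sub}
Let $\M^n$ be a Minkowski space with $n\ge4$. Then
\[
2j(\M^n)-1\le\frac{n+1}{n-3}\,(2j_{n-1}-1).
\]
In particular, if $2R(K)\le(1+\eps)D(K)$ for all subdimensional $K$ and $\eps\le\frac1{150}$, then $\dbm(\M^n,\ell_\infty^n)\le1+13\eps$.
\end{theorem}

The Jung constant $j(X)$ of a real Banach space $X$ is the supremum of $R/D$ over its bounded sets. The space $X$ is \emph{$\lambda$-injective}, or a $\mathcal P_\lambda$-space, if it is the range of a projection of norm at most $\lambda$ in every Banach space containing it. By the theorem of Goodner, Nachbin, and Kelley \cite{Goodner,Kelley,Nachbin}, the $1$-injective spaces are the spaces $C(\Omega)$ with $\Omega$ \emph{Stonean}, that is, compact, Hausdorff, and extremally disconnected. Davis \cite{Davis} proved that these are also exactly the spaces with $j(X)=1/2$. Our main result is the stable form of these theorems.

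\begin{theorem}\label{thm:banach}
There is an absolute constant $\eps_0>0$ with the following property. If $X$ is a real Banach space with $2j(X)<1+\eps$ and $\eps\le\eps_0$, then there is a Stonean space $\Omega$ such that
\[
\dbm(X,C(\Omega))\le1+2\eps+15\eps^2 .
\]
\end{theorem}

It is a long-standing problem whether every $\lambda$-injective space is isomorphic to a $1$-injective space (see the survey \cite{ZippinSurvey}). Theorem \ref{thm:banach} solves it for $\lambda$ near $1$.

\begin{corollary}\label{cor:inj}
Every $\lambda$-injective real Banach space with $\lambda<1+\eps_0$ is isomorphic to a $1$-injective space.
\end{corollary}

The closest earlier results concern either special spaces or projection constants. A space of continuous functions on a compact set that is $\lambda$-injective with $\lambda<2$ is $1$-injective \cite{Amir62,IS}, and the same conclusion holds if its Jung constant is less than $1$ \cite{Amir85}. Zippin \cite{Zippin} showed that $n$-dimensional $\lambda$-injective spaces are close to $\ell_\infty^n$, uniformly in $n$, when $\lambda$ is close to $1$. A linear rate in that setting is the subject of the recent preprint \cite{Linear}. Our hypothesis is weaker, since $2j(X)\le\lambda$ and no linear operator is given. To our knowledge, Corollary \ref{cor:inj} was not known for any $\lambda>1$ in general Banach spaces.

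We do not determine the largest admissible range of $\eps$, and our value of $\eps_0$ is very small. Euclidean spaces show that no dimension-free bound holds in the whole range $j<1/\sqrt2$. In Proposition \ref{prop:threshold} we prove that $1/\sqrt2$ is the exact threshold for a weaker conclusion.

Section 2 contains the notation and the basic lemmas on intersecting balls. Theorems \ref{thm:finite} and \ref{thm:sub} are proved in Sections 3 and 4. Section 5 treats general Banach spaces, and Section 6 discusses the threshold.

\section{Preliminaries}

Throughout, $X\neq\{0\}$ is a real Banach space with unit ball $\B$ and unit sphere $\Sp$. The dual unit ball $\B^*$ carries the weak$^*$ topology. We write $B(x,\rho):=x+\rho\B$, and say that $f\in\B^*$ \emph{norms} $x$ if $f(x)=\norm x$. Two balls intersect if and only if the distance of their centers is at most the sum of their radii. The distance $\dbm(X,Y)$ is the infimum of $\norm\Phi\norm{\Phi^{-1}}$ over all isomorphisms $\Phi:X\to Y$.

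We use the following part of the characterization of optimal containment \cite[Theorem 2.3]{BK}.

\begin{proposition}\label{prop:opt}
Let $K\subset\B\subset\M^n$ be compact and convex with $R(K)=1$. Then there are $k\le n+1$ points $p_i\in K$ and extreme points $f_i$ of $\B^*$ such that $f_i(p_i)=1$ and $0\in\conv\{f_1,\dots,f_k\}$.
\end{proposition}

The next two facts are due to Gleason \cite{Gleason}.

\begin{proposition}\label{prop:gleason}
\begin{enumerate}[i)]
\item For every compact Hausdorff space $Y$ there are a Stonean space $\Omega$ and a continuous surjection $\pi:\Omega\to Y$ that maps no proper closed subset of $\Omega$ onto $Y$.
\item Every continuous surjection from a compact Hausdorff space onto a Stonean space has a continuous right inverse.
\end{enumerate}
\end{proposition}

In the rest of this section, and in Section 5, we assume $0<\eps\le\frac1{30}$ and
\begin{equation}\tag{J}\label{eq:J}
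\begin{gathered}
\text{for all $L>0$, every set of diameter at most $2L$}\\
\text{lies in a ball of radius $(1+\eps)L$.}
\end{gathered}
\end{equation}
This holds if $2j(X)<1+\eps$, and in finite dimensions also if $2j(X)=1+\eps$. Our first lemma is a quantitative form of the passage from equal to arbitrary radii in Davis' theorem.

\begin{lemma}\label{lem:balls}
Let $B(x_a,\rho_a)$ be any family of pairwise intersecting balls with radii at most $L$. Then there is a point $z$ with $\norm{z-x_a}\le\rho_a+\eps L$ for all $a$.
\end{lemma}

\begin{proof}
The union of the balls $B(x_a,L-\rho_a)$ has diameter at most $2L$. If it lies in $B(z,(1+\eps)L)$, then $\norm{z-x_a}+L-\rho_a\le(1+\eps)L$.
\end{proof}

For $s\in[1,\frac74]$ we define
\[
\kappa(s):=\frac{\eps s}{2-s},\qquad\psi(s):=\frac{1+\kappa(s)}{1-\kappa(s)},\qquad s_\eps:=1+2\eps+15\eps^2\le\frac{13}{12}.
\]

\begin{lemma}\label{lem:peak}
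Let $s\in[1,\frac74]$, let $v_a\in\Sp$ be any family with $\norm{v_a-v_b}\le s$ for all $a,b$, and let $f_a$ norm $v_a$. Then there is a point $z$ with
\[
\norm z\le1+\kappa(s)\qquad\text{and}\qquad f_a(z)\ge1-\kappa(s)\quad\text{for all }a.
\]
\end{lemma}

\begin{proof}
Put $L:=s/(2-s)\ge1$, so that $(1+L)s=2L$ and $\eps L=\kappa(s)$. The balls $B((1+L)v_a,L)$ intersect pairwise, and each of them meets $\B$ in $v_a$. Lemma \ref{lem:balls}, applied to these balls and $\B$, gives $z$ with $\norm z\le1+\eps L$ and $f_a(z)\ge(1+L)-(L+\eps L)$.
\end{proof}

\begin{lemma}\label{lem:psi}
The function $\psi$ maps $[1,\frac74]$ into itself, and $\psi(s)<s$ on $[s_\eps,\frac74]$. Its iterates at any starting point lie in $[1,s_\eps]$ from some step on.
\end{lemma}

\begin{proof}
The function $\psi$ is continuous, increasing, and at least $1$. The inequality $\psi(s)<s$ is equivalent to
\[
Q(s):=(s-1)(s-2)+\eps s(s+1)<0 .
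\]
We have $Q(\frac74)=(77\eps-3)/16<0$. With $u:=s_\eps-1\le\min\{\frac52\eps,\frac1{12}\}$ we obtain
\[
Q(s_\eps)/\eps=-15\eps(1-u)+u(5+u)\le\left(-\tfrac{55}4+\tfrac{305}{24}\right)\eps<0 .
\]
Since $Q$ is convex, it is negative on $[s_\eps,\frac74]$. Hence $s-\psi(s)$ has a positive minimum on this interval, and $\psi$ maps $[1,s_\eps]$ into itself.
\end{proof}

\section{Minkowski spaces with a thin diagram}

We recover the axes of the cube from the following configurations. Unit vectors with prescribed sums and differences also occur in a conjecture of Makeev, which is discussed in \cite[Section 5]{Linear}.

\begin{definition}
Vectors $e_1,\dots,e_d\in\Sp$ form an \emph{$s$-system} if $\norm{e_k\pm e_l}\le s$ for all $k\ne l$ and both signs.
\end{definition}

The plan is to take a largest system for a large value of $s$, reduce $s$ without losing any vector, and use the room gained to split one of its vectors. The interplay of maximality and error reduction is reminiscent of Kitaev's work on approximate $C^*$-algebras \cite{Kitaev}.

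\begin{lemma}\label{lem:system}
Assume \eqref{eq:J} with $0<\eps\le\frac1{30}$. Let $e_1,\dots,e_d$ be an $s$-system with $s\in[1,\frac74]$, and let $f_l$ norm $e_l$.
\begin{enumerate}[i)]
\item For all $a\in\R^d$ we have $\sum_l|a_l|\le\psi(s)\norm{\sum_la_lf_l}$. In particular, $d\le\dim(X)$.
\item There is a $\psi(s)$-system with $d$ elements.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\kappa:=\kappa(s)$. For $\sigma\in\{-1,1\}^d$, apply Lemma \ref{lem:peak} to the vectors $\sigma_le_l$. This gives $z_\sigma$ with $\norm{z_\sigma}\le1+\kappa$ and $\sigma_lf_l(z_\sigma)\ge1-\kappa$ for all $l$. Choosing $\sigma_l$ as the sign of $a_l$ proves i).

For ii), let $\mathbb E$ denote the average over $\sigma$ and put $y_l:=\mathbb E\,\sigma_lz_\sigma$. Then $\norm{y_l}\ge f_l(y_l)\ge1-\kappa$. For $k\ne l$ and $\alpha,\beta\in\R$,
\[
\norm{\alpha y_k+\beta y_l}\le(1+\kappa)\,\mathbb E|\alpha\sigma_k+\beta\sigma_l|=(1+\kappa)\max\{|\alpha|,|\beta|\}.
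\]
Thus the vectors $y_l/\norm{y_l}$ form a $\psi(s)$-system.
\end{proof}

The following hexagons will show that the coefficient $2$ is optimal.

\begin{example}\label{ex:hex}
For $0<\delta\le\frac12$, let $\M^2$ have the unit ball
\[
\B=\{\xi\in\R^2:|\xi_1|\le1,\ |\xi_2|\le1,\ |\xi_1+\xi_2|\le2-\delta\}.
\]
Then $2j(\M^2)\le1+\frac\delta{4-\delta}$ and $\dbm(\M^2,\ell_\infty^2)\ge1+\frac\delta{2+\delta}$.
\end{example}

\begin{proof}
Let $K\subset\B$ with $R(K)=1$. If two of the functionals in Proposition \ref{prop:opt} are opposite, then $D(K)=2$. Otherwise, up to replacing $K$ by $-K$, there are $p,p',q\in K$ with $p_1=p'_2=1$ and $q_1+q_2=-(2-\delta)$. Then $2D(K)\ge(p_1-q_1)+(p_2'-q_2)=4-\delta$, which proves the first claim.

Write $\dbm(\M^2,\ell_\infty^2)=2/(2-\eta)$. It remains to show $\eta\ge\delta/(1+\delta)$, so assume the contrary. The coordinates of an optimal isomorphism onto $\ell_\infty^2$ give $f,f'\in\B^*$ with $\norm{f\pm f'}\ge2-\eta$. Hence there are vertices $v,v'$ of $\B$ with
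\[
f(v),\ f'(v),\ f(v'),\ -f'(v')\ \ge\ 1-\eta .
\]
In particular, $\norm{v\pm v'}\ge2-2\eta>1$. Up to sign, the vertices of $\B$ are $a=(1,-1)$, $b=(1,1-\delta)$, and $c=b-\delta a$. So, up to sign, one of $v,v'$ is $a$ and the other is some $w\in\{b,c\}$. For a suitable $\sigma\in\{-1,1\}$, the point $w+\sigma\delta a$ belongs to $\B$. Since $f(a)f(w)$ and $f'(a)f'(w)$ have opposite signs, one of $f,f'$ has absolute value at least $(1+\delta)(1-\eta)>1$ at this point, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:finite}]
If $\norm\cdot_\infty\le\norm\cdot\le s\norm\cdot_\infty$ in suitable coordinates, then $2R(K)\le sD(K)$ for every $K$, because $j(\ell_\infty^n)=1/2$. This is the lower bound. The optimality of the coefficient $2$ follows from Example \ref{ex:hex} as $\delta\to0$.

For the upper bound we may assume \eqref{eq:J} with $\eps>0$, the case $\eps=0$ following by a limit. Let $d$ be the largest size of a $\frac74$-system. By Lemma \ref{lem:system} i) we have $1\le d\le n$. Repeated use of Lemma \ref{lem:system} ii), together with Lemma \ref{lem:psi}, yields an $s_\eps$-system $e_1,\dots,e_d$. Let $f_l$ norm $e_l$. If $d=n$, then Lemma \ref{lem:system} i) shows that the dual of $\M^n$ has distance at most $\psi(s_\eps)\le s_\eps$ from $\ell_1^n$, and we are done.

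Suppose $d<n$, and choose $x\in\Sp$ with $f_l(x)=0$ for all $l$. By maximality, $e_1,\dots,e_d,x$ is not a $\frac74$-system. After renumbering and possibly changing the sign of $x$, we have $\norm{e_1+x}>\frac74$. Put
\[
\alpha:=\norm{e_1+\tfrac23x},\quad\beta:=\norm{e_1-\tfrac23x},\quad a:=\frac{e_1+\frac23x}\alpha,\quad b:=\frac{e_1-\frac23x}\beta .
\]
Then $\alpha>\frac74-\frac13=\frac{17}{12}$ and $\beta\ge f_1(e_1-\frac23x)=1$, while $\alpha,\beta\le\frac53$. We claim that $a,b,e_2,\dots,e_d$ is a $\frac74$-system.

From $\frac53(a+b)=2e_1+(\frac53-\alpha)a+(\frac53-\beta)b$ we obtain
\[
\norm{a+b}\le2-\tfrac35(\alpha+\beta-2)\le\tfrac74 .
\]
Moreover,
\[
\norm{a-b}\le\left|\tfrac1\alpha-\tfrac1\beta\right|+\tfrac23\left(\tfrac1\alpha+\tfrac1\beta\right)\le\tfrac25+\tfrac43<\tfrac74 .
\]
Finally, for $l\ge2$ we write $a\pm e_l=\frac1\alpha(e_1\pm e_l+\frac23x)\pm(1-\frac1\alpha)e_l$ and get
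\[
\norm{a\pm e_l}\le1+\frac{s_\eps+\frac23-1}\alpha\le s_\eps+\tfrac23\le\tfrac74 .
\]
The same estimate holds for $b$. We have found a $\frac74$-system with $d+1$ elements, a contradiction.
\end{proof}

\section{The subdimensional boundary}

We first need a version of Lemma \ref{lem:balls} that uses only sets of $n$ points.

\begin{lemma}\label{lem:nballs}
Let $B(x_l,\rho_l)$, $l=1,\dots,n$, be pairwise intersecting balls in $\M^n$ with radii at most $1$. Then there is a point $z$ with $\norm{z-x_l}\le\rho_l+2j_{n-1}-1$ for all $l$.
\end{lemma}

\begin{proof}
Let $\delta:=\min_z\max_l(\norm{z-x_l}-\rho_l)$. We may assume that $\delta>0$ and that the minimum is attained at $0$. Let $I$ be the set of all $l$ with $\norm{x_l}=\rho_l+\delta$. For $l\in I$ put $t_l:=(\rho_l+\delta)/(1+\delta)$ and $x_l':=x_l/t_l$. Since $\norm{x_l'-x_l}=1-\rho_l$, the subdimensional set $K:=\conv\{x_l':l\in I\}$ has diameter at most $2$.

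Suppose that some $z$ satisfies $\norm{z-x_l'}<1+\delta$ for all $l\in I$. Then $\norm{t_lz-x_l}<\norm{x_l}$, and by convexity $\norm{tz-x_l}<\norm{x_l}$ for all $l\in I$ and all small $t>0$. This contradicts the minimality of $\delta$. Hence $1+\delta\le R(K)\le2j_{n-1}$.
\end{proof}

The proof of Theorem \ref{thm:sub} is an averaging argument in the spirit of Lindenstrauss' passage from four balls to finitely many \cite{Lindenstrauss}.

\begin{proof}[Proof of Theorem \ref{thm:sub}]
Put $\delta:=2j(\M^n)-1\in[0,1]$ and $\gamma:=2j_{n-1}-1$. By Helly's theorem, there are points $x_0,\dots,x_n$ with mutual distances at most $2$ and circumradius $1+\delta$. Let $c$ be a circumcenter.

For each two-element set $P\subset\{0,\dots,n\}$, apply Lemma \ref{lem:nballs} to $B(c,\delta)$ and the $n-1$ balls $B(x_l,1)$, $l\notin P$. The resulting point $z_P$ satisfies $\norm{z_P-x_l}\le1+\gamma$ for $l\notin P$. For $l\in P$ it satisfies
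\[
\norm{z_P-x_l}\le\norm{z_P-c}+\norm{c-x_l}\le1+\gamma+2\delta .
\]
Each index lies in the fraction $2/(n+1)$ of the sets $P$. Using the average of all $z_P$ as a center, we obtain $\delta\le\gamma+4\delta/(n+1)$, which is the first claim. In particular $\delta\le5\gamma$, and the second claim follows from Theorem \ref{thm:finite}, since $2\delta+15\delta^2\le\frac52\delta$ for $\delta\le\frac1{30}$.
\end{proof}

\begin{remark}
In the exact case, sets of four points suffice to recognize parallelotopes \cite{Hanner}. For dimension-free stability, no fixed number $m$ of points suffices. Indeed, using the center of the smallest axis-parallel box, one sees that any $m$ points in $\ell_p^n$ satisfy $2R\le\binom m2^{1/p}D$. However, $\dbm(\ell_p^n,\ell_\infty^n)=n^{1/p}$ for $p\ge2$.
\end{remark}

\section{Banach spaces with small Jung constant}

In infinite dimensions there is no largest system, and there need not be any axes to find, as $L_\infty[0,1]$ shows. Instead, we construct functionals that behave like point evaluations. The main difficulty is that each use of \eqref{eq:J} causes an error, while arbitrarily many uses are needed. Lemma \ref{lem:norming} shows how to keep these errors from adding up.

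For $w\in\Sp$ and $\theta>0$, define the \emph{slice} $S(w,\theta):=\{f\in\B^*:f(w)\ge1-\theta\}$. The first lemma is a standard farthest point argument and does not use \eqref{eq:J}.

\begin{lemma}\label{lem:slice}
Let $y,x_1,x_2\in\Sp$ and $0<\alpha\le\frac14$. There are $w\in\Sp$ with $\norm{w-y}\le2\alpha$ and $f_0\in\B^*$ such that $|f(x_i)-f_0(x_i)|\le\alpha$ for $i=1,2$ and all $f\in S(w,\alpha^3/5)$.
\end{lemma}

\begin{proof}
Let $f_0$ maximize $F(f):=f(y)+\frac\alpha4\sum_if(x_i)^2$ on $\B^*$, and put $w':=y+\frac\alpha2\sum_if_0(x_i)x_i$. For all $f\in\B^*$,
\[
0\ge F(f)-F(f_0)=f(w')-f_0(w')+\frac\alpha4\sum_i\big(f(x_i)-f_0(x_i)\big)^2 .
\]
Hence $f_0$ norms $w'$. Since $\norm{w'-y}\le\alpha$, we have $\frac34\le\norm{w'}\le\frac54$, and $w:=w'/\norm{w'}$ has the required properties.
\end{proof}

From now on let $\tau:=\frac1{400}$. The next lemma provides cut-offs. In a space of continuous functions, $c_\eta(x)$ would be the function $\operatorname{sign}(x)\max\{|x|-1+\eta,0\}/\eta$.

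\begin{lemma}\label{lem:cutoff}
For every $\eta\in(0,\frac12]$ there are numbers $\theta(\eta)\in(0,\tau]$ and $\eps(\eta)>0$, independent of $X$, with the following property. If \eqref{eq:J} holds with $\eps\le\eps(\eta)$, then there is an odd map $c_\eta:\Sp\to X$ such that:
\begin{enumerate}[i)]
\item $1-\tau\le\norm{c_\eta(x)}\le1+\tau$ for all $x\in\Sp$.
\item For all $y,x_1,x_2\in\Sp$ there is $w\in\Sp$ with $\norm{w-y}\le\tau$ such that, for each $i$, one of the two inequalities
\[
f(x_i)\ge1-\eta,\qquad f(c_\eta(x_i))\le\tau
\]
holds throughout $S(w,\theta(\eta))$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put
\[
\gamma:=\frac\tau4,\quad\alpha:=\frac{\eta\gamma}4,\quad L:=\frac5{\alpha^3},\quad\theta(\eta):=\frac\gamma{1+L},\quad\eps(\eta):=\frac\gamma{2L}.
\]
All balls below have radius at most $L$, so the error in Lemma \ref{lem:balls} is at most $\gamma/2$.

For $x\in\Sp$ let
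\[
P(x):=\{p\in X:\norm p\le1+\gamma,\ \norm{p-x/\eta}\le1/\eta+\gamma\}.
\]
The balls $B(p,1+\gamma)$, $p\in P(x)$, all contain $0$ and all meet $B(x/\eta,1/\eta-1)$. By Lemma \ref{lem:balls} there is a point $c_\eta(x)$ with
\begin{equation}\label{eq:cut}
\begin{aligned}
\norm{c_\eta(x)-x/\eta}&\le1/\eta-1+\gamma/2,\\
\norm{c_\eta(x)-p}&\le1+3\gamma/2\qquad\text{for all }p\in P(x).
\end{aligned}
\end{equation}
As $P(-x)=-P(x)$, we can choose $c_\eta$ to be odd. Since $0\in P(x)$, \eqref{eq:cut} implies i).

For ii), take $w$ and $f_0$ from Lemma \ref{lem:slice}, and let $x\in\{x_1,x_2\}$. Note that $S(w,\theta(\eta))\subset S(w,1/L)$. If $f_0(x)\ge1-\eta+\alpha$, the first inequality in ii) holds throughout $S(w,1/L)$. Otherwise we have $f(x)\le1-\eta+2\alpha$ on $S(w,1/L)$, and therefore
\[
\norm{x/\eta+(1+L)w}\le(1+2\alpha)/\eta+L .
\]
Indeed, the functionals in $S(w,1/L)$ obey this bound by the preceding estimate, and the others satisfy $(1+L)f(w)\le L$. Hence the three balls
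\[
\B,\qquad B\big(x/\eta,(1+2\alpha)/\eta\big),\qquad B\big(-(1+L)w,L\big)
\]
intersect pairwise. Lemma \ref{lem:balls} gives a point $p\in P(x)$ with $\norm{p+(1+L)w}\le L+\gamma/2$. For $f\in S(w,\theta(\eta))$ we obtain
\[
f(p)\le L+\gamma/2-(1+L)(1-\theta(\eta))=-1+3\gamma/2,
\]
and \eqref{eq:cut} yields $f(c_\eta(x))\le3\gamma\le\tau$.
\end{proof}

We now fix
\[
\eta:=\tfrac1{20},\qquad\theta:=\theta(\eta),\qquad\eps_0:=\min\{\eps(\eta),\eps(\theta),\tfrac1{30}\},
\]
and assume \eqref{eq:J} with $\eps\le\eps_0$. Thus both a mild cut-off $c_\eta$ and a steep cut-off $c_\theta$ are available. For $x\in\Sp$ write $\hat x:=c_\eta(x)/\norm{c_\eta(x)}$, and let $T$ be the set of all $f\in\B^*$ such that
\begin{equation}\label{eq:T}
f(\hat x)>\tfrac1{20}\quad\Longrightarrow\quad f(x)\ge\tfrac9{10}
\end{equation}
for every $x\in\Sp$. The set $T$ is compact and $0$-symmetric.

\begin{lemma}\label{lem:norming}
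For every $y\in\Sp$ there is $f\in T$ with $f(y)\ge\frac9{10}$.
\end{lemma}

\begin{proof}
By compactness, it suffices to achieve \eqref{eq:T} for finitely many vectors $x_1,\dots,x_m\in\Sp$.

We define $w_k\in\Sp$, $u_k:=c_\theta(w_k)$, and $S_k:=S(w_k,\theta)$ recursively, starting from $w_0:=y$. For $k\ge1$, let $w_k$ be given by Lemma \ref{lem:cutoff} ii) with parameter $\eta$, applied to the unit vector $u_{k-1}/\norm{u_{k-1}}$ and to $x_k$. Then $\norm{w_k-u_{k-1}}\le2\tau$, so that
\begin{equation}\label{eq:nested}
f(u_{k-1})\ge1-3\tau\qquad\text{for all }f\in S_k .
\end{equation}
Moreover, one of the inequalities $f(x_k)\ge1-\eta$ and $f(c_\eta(x_k))\le\tau$ holds throughout $S_k$.

\emph{Claim.} Let $0\le k\le l\le m$ and $\norm v\le2$. If $f(v)\ge\beta$ for all $f\in S_k$, then
\begin{equation}\label{eq:claim}
\norm{5u_l-v}\le5-\beta+13\tau .
\end{equation}

We use induction on $l$. Note that $\beta\le2$, and that $q:=5u_l-v$ satisfies $0<\norm q\le8$. Apply Lemma \ref{lem:cutoff} ii) with parameter $\theta$ to $q/\norm q$, $w_k$, and $w_l$, and let $g$ norm the resulting vector. Then $g(q)\ge\norm q-8\tau$, and
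\begin{equation}\label{eq:alt}
g(u_i)>\tau\quad\Longrightarrow\quad g\in S_i\qquad\text{for }i\in\{k,l\}.
\end{equation}
It suffices to show $g(q)\le5-\beta+5\tau$. If $g(u_l)\le\tau$, this follows from $g(q)\le5\tau+2$.

So let $g(u_l)>\tau$. We show that $g(u_k)>\tau$ as well, which is trivial for $k=l$. For $k<l$, \eqref{eq:alt} and \eqref{eq:nested} give $g(u_{l-1})\ge1-3\tau$, which settles the case $k=l-1$. For $k<l-1$, we apply the induction hypothesis to the indices $k+1\le l-1$, the vector $u_k$, and the bound $1-3\tau$ from \eqref{eq:nested}. It gives $\norm{5u_{l-1}-u_k}\le4+16\tau$, and thus
\[
g(u_k)\ge5(1-3\tau)-(4+16\tau)=1-31\tau>\tau .
\]
Now \eqref{eq:alt} shows $g\in S_k$. Hence $g(v)\ge\beta$ and $g(q)\le5(1+\tau)-\beta$, which proves the claim.

Let $f$ norm $u_m$, so that $f(u_m)\ge1-\tau$. In the situation of the claim, \eqref{eq:claim} with $l=m$ gives $f(v)\ge\beta-18\tau$. For $k=0$ and $v=y$ this reads $f(y)\ge1-\theta-18\tau\ge\frac9{10}$. For $k\ge1$ we take $v=x_k$ or $v=-c_\eta(x_k)$ and obtain
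\[
f(x_k)\ge1-\eta-18\tau\ge\tfrac9{10}\qquad\text{or}\qquad f(\hat x_k)\le\frac{19\tau}{1-\tau}\le\tfrac1{20}.\qedhere
\]
\end{proof}

Next, we embed $X$ into a space $C(\Omega)$ in such a way that every clopen set almost supports a non-negative unit vector.

\begin{definition}
Let $\Omega$ be Stonean, $s\ge1$, and $\zeta\ge0$. A linear map $\Psi:X\to C(\Omega)$ is an \emph{$(s,\zeta)$-embedding} if
\[
\norm{\Psi x}_\infty\le\norm x\le s\norm{\Psi x}_\infty\qquad\text{for all }x\in X,
\]
and for every non-empty clopen $A\subset\Omega$ there is $e_A\in\Sp$ with $\Psi e_A\ge-\zeta$ on $\Omega$ and $\Psi e_A\le\zeta$ on $\Omega\setminus A$.
\end{definition}

\begin{lemma}\label{lem:embed}
There is a $(\frac{10}9,\frac1{20})$-embedding of $X$ into some $C(\Omega)$.
\end{lemma}

\begin{proof}
Consider the compact $0$-symmetric subsets of $T$ on which every $y\in\Sp$ attains a value of at least $\frac12$. By Lemma \ref{lem:norming}, $T$ is such a set. By compactness and Zorn's lemma, there is a minimal one, $T_0$. Applying its defining property to $\hat x$ and using \eqref{eq:T}, we see that
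\begin{equation}\label{eq:T0}
\max_{f\in T_0}f(x)\ge\tfrac9{10}\qquad\text{for all }x\in\Sp .
\end{equation}

Let $O\subset T_0$ be non-empty and relatively open. By minimality, there is $x\in\Sp$ with $|f(x)|<\frac12$ on $T_0\setminus(O\cup-O)$. By \eqref{eq:T0}, after possibly changing the sign of $x$, some $f\in O$ satisfies $f(x)\ge\frac9{10}$. Hence $O':=\{f\in O:f(x)>\frac{17}{20}\}$ is non-empty and open. Choose $x'$ for $O'$ in the same way. Then $\norm{x+x'}>\frac74$, and we put $y:=(x+x')/\norm{x+x'}$.

If $f\in T_0$ and $f(\hat y)>\frac1{20}$, then \eqref{eq:T} gives $f(x)+f(x')>\frac9{10}\cdot\frac74>\frac32$. So both summands exceed $\frac12$. The bound on $f(x')$ forces $f\in O'\cup-O'$, and the bound on $f(x)$ excludes $-O'$. Thus $e_O:=\hat y$ satisfies
\begin{equation}\label{eq:eO}
f(e_O)\le\tfrac1{20}\qquad\text{for all }f\in T_0\setminus O .
\end{equation}

By Zorn's lemma, there is a maximal relatively open set $H\subset T_0$ with $H\cap-H=\emptyset$. We saw above that every non-empty open subset of $T_0$ contains a non-zero functional. Therefore $H\cup-H$ is dense in $T_0$: otherwise, for a suitable $x$, we could add to $H$ all $f\notin\cl(H\cup-H)$ with $f(x)>0$.

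Let $\pi:\Omega\to\cl(H)$ be as in Proposition \ref{prop:gleason} i), and define $(\Psi x)(\omega):=\pi(\omega)(x)$. The required norm estimates follow from \eqref{eq:T0}. For a non-empty clopen set $A$, the compact set $\pi(\Omega\setminus A)$ is a proper subset of $\cl(H)$. Hence $O:=H\setminus\pi(\Omega\setminus A)$ is non-empty and open in $T_0$, and we put $e_A:=e_O$. By \eqref{eq:eO}, $\Psi e_A\le\frac1{20}$ outside $A$. For $f\in H$ we have $-f\notin O$, so $f(e_A)\ge-\frac1{20}$. This inequality extends to $\cl(H)$ by continuity.
\end{proof}

The last lemma replaces Lemma \ref{lem:system}. It makes the embedding surjective and reduces its distortion.

\begin{lemma}\label{lem:improve}
Let $\Psi:X\to C(\Omega)$ be an $(s,\zeta)$-embedding with $s(1+2\zeta)\le\frac54$, and put $s':=s(1+\zeta)$. Then there is a bijective $(\psi(s'),0)$-embedding $\Phi:X\to C(\Omega)$.
\end{lemma}

\begin{proof}
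Let $f_A$ norm $e_A$. Let $G$ be the set of all $(\omega,f)\in\Omega\times\B^*$ such that $f\in\cl\{f_A:A\subset U\}$ for every clopen $U\ni\omega$. The set $G$ is closed, and by compactness it projects onto $\Omega$. Proposition \ref{prop:gleason} ii) yields a continuous map $\omega\mapsto f_\omega$ with $(\omega,f_\omega)\in G$. Define $(\Phi x)(\omega):=f_\omega(x)$. Then $\norm\Phi\le1$.

We first show that $\Phi$ is injective. Let $x\in\Sp$, $\omega\in\Omega$, $\beta:=(\Psi x)(\omega)$, and $\gamma>0$. Choose a clopen $U\ni\omega$ on which $\Psi x\le\beta+\gamma$. For $A\subset U$ put $v:=x+(1-\beta)e_A$. Then $\Psi v\le1+\gamma$ on $A$, $\Psi v\le1+2\zeta$ outside $A$, and $\Psi v\ge-1-2\zeta$ everywhere. Hence
\[
f_A(x)+1-\beta=f_A(v)\le s(1+2\zeta+\gamma).
\]
Passing to the closure and letting $\gamma\to0$ gives $(\Phi x)(\omega)\le(\Psi x)(\omega)+\frac14$. The same holds for $-x$, so $\norm{\Phi x}_\infty\ge\frac45-\frac14>0$.

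Now let $\varphi:\Omega\to\{-1,1\}$ be continuous, and consider all non-empty clopen sets $A$ on which $\varphi$ has a constant value $\sigma_A$. The functions $\varphi\cdot\Psi(\sigma_Ae_A)$ take their values in $[-\zeta,1]$. Hence the unit vectors $\sigma_Ae_A$ have mutual distances at most $s'$. With $\kappa:=\kappa(s')$, Lemma \ref{lem:peak} gives a point $z$ with $\norm z\le1+\kappa$ and $\sigma_Af_A(z)\ge1-\kappa$ for all these $A$. Thus $1-\kappa\le\varphi\cdot\Phi z\le1+\kappa$, that is,
\[
\norm{\Phi z-\varphi}_\infty\le\kappa .
\]
Since $\Omega$ is totally disconnected, the convex combinations of such functions $\varphi$ are dense in the unit ball of $C(\Omega)$. Successive approximation now shows that $\Phi$ is onto and that $\norm{\Phi^{-1}}\le(1+\kappa)/(1-\kappa)=\psi(s')$. The normalized preimages of the indicator functions of clopen sets show that $\Phi$ is a $(\psi(s'),0)$-embedding.
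\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:banach}]
Condition \eqref{eq:J} holds. The embedding of Lemma \ref{lem:embed} has $s(1+2\zeta)=\frac{11}9\le\frac54$ and $s(1+\zeta)=\frac76$. So Lemma \ref{lem:improve} gives a bijective $(\psi(\frac76),0)$-embedding. As $\psi$ maps $[1,\frac76]$ into itself, we may apply Lemma \ref{lem:improve} repeatedly. By Lemma \ref{lem:psi}, after finitely many steps we reach an isomorphism onto $C(\Omega)$ of distortion at most $s_\eps$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:inj}]
Embed $X$ isometrically into some $\ell_\infty(\Gamma)$, and let $P$ be a projection onto $X$ with $\norm P\le\lambda$. A set $K\subset X$ of diameter $D$ lies in a ball of $\ell_\infty(\Gamma)$ with radius $D/2$ and some center $c$. Then $\norm{x-Pc}=\norm{P(x-c)}\le\lambda D/2$ for all $x\in K$. Hence $2j(X)\le\lambda$, and Theorem \ref{thm:banach} applies.
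\end{proof}

\section{The Euclidean threshold}

The Jung constant of Euclidean $n$-space is $\sqrt{n/(2n+2)}<1/\sqrt2$ \cite{Jung}, and all linear images of its unit ball are ellipsoids. As soon as the Jung constant stays away from $1/\sqrt2$, a cube of proportional dimension appears.

\begin{proposition}\label{prop:threshold}
Let $j(\M^n)\le(1-\gamma)/\sqrt2$ with $\gamma\in(0,1)$. Then there are $d\ge\gamma^2n$ and a linear map $\Phi:\R^n\to\R^d$ such that
\[
\tfrac\gamma2[-1,1]^d\subset\Phi(\B)\subset[-1,1]^d .
\]
\end{proposition}

\begin{proof}
By John's theorem \cite{John}, there is a Euclidean norm $|\cdot|\ge\norm\cdot$ and a probability measure $\mu$ on the points $u$ with $|u|=\norm u=1$ such that $\int\langle u,x\rangle^2\,d\mu(u)=|x|^2/n$ for all $x$. For $|x|=1$, the set of all $u$ with $|\langle u,x\rangle|>\gamma$ has measure at most $1/(\gamma^2n)$. We can therefore greedily choose $d\ge\gamma^2n$ such points $u_l$ with $|\langle u_k,u_l\rangle|\le\gamma$ for $k\neq l$. Let $f_l$ norm $u_l$ and put $\Phi:=(f_1,\dots,f_d)$.

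For $\sigma\in\{-1,1\}^d$, the set $\{0,\sigma_1u_1,\dots,\sigma_du_d\}$ has diameter at most $\sqrt{2+2\gamma}$. Its circumradius is thus at most $(1-\gamma)\sqrt{1+\gamma}\le1-\gamma/2$. A circumcenter $z$ lies in $\B$ and satisfies $\sigma_lf_l(z)\ge\gamma/2$ for all $l$. Hence the support function of $\Phi(\B)$ is at least $\frac\gamma2\norm\cdot_1$, which proves the left inclusion. The right inclusion is clear.
\end{proof}

Between the Jung constants $31/60$ and $1/\sqrt2$, we do not know whether the whole unit ball must resemble a cube.

\begin{question}
Does $j(\M^n)\le(1-\gamma)/\sqrt2$ imply a bound on $\dbm(\M^n,\ell_\infty^n)$ that depends only on $\gamma$?
\end{question}

\end{document}
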